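\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\Ascr{\mathcal A}\def\Bscr{\mathcal B}\def\Cscr{\mathcal C}
\def\Dscr{\mathcal D}\def\Fscr{\mathcal F}\def\Gscr{\mathcal G}
\def\Lscr{\mathcal L}\def\Oscr{\mathcal O}\def\Pscr{\mathcal P}
\def\Qscr{\mathcal Q}\def\Rscr{\mathcal R}\def\Tscr{\mathcal T}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\Ser{\mathbb S}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\perf}{perf}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
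\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{Disconnected Stab for projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for all sufficiently large $n$ the space $\Stab(\PP^n)$ of Bridgeland stability conditions on complex projective space has infinitely many connected components, even modulo autoequivalences. The components are told apart by arithmetic: for every odd prime $p$ there is one whose points are fixed by exactly those automorphisms of $\CC$ which fix the $p$-th roots of unity. The stability conditions we construct satisfy the support property. As a consequence, the Grassmannians of a vector space of large dimension also have stability spaces with infinitely many components.
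\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Projective spaces and disconnected Stab}
In \S\ref{sec:main} we find an integer $n_0$ such that, for every $n\geq n_0$, both $\Stab(\PP^n)$ and $\Stab(\PP^n)/\Aut\Dscr^b(\PP^n)$ have infinitely many connected components (Theorem \ref{thm:main}). The group $\Aut(\CC)$ of field automorphisms acts on $\Stab(\PP^n)$, and the stabiliser of a point depends only on its component. For every odd prime $p$ we construct a stability condition, with the support property, whose stabiliser is $\Aut(\CC/\QQ(e^{2\pi i/p}))$. The integer $n_0$ does not depend on $p$.

The known results on projective spaces point the other way. Okada \cite{Okada} showed that $\Stab(\PP^1)\cong\CC^2$. Li \cite{LiPlane} proved that the principal component of $\Stab(\PP^2)$ is contractible, and Wu and Zhang \cite{WuZhang} conjecture the same for $\PP^3$.

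The first smooth projective varieties with disconnected $\Stab$ were found by Nordskova \cite{Nordskova}. They include very general quintic threefolds, a weak Fano threefold and a Fano fivefold of Picard rank two. Ouchi and Yoshida \cite{OY} added many Calabi--Yau and weak Fano examples; see also \cite{MaoWu} for the homotopy types of components. The examples of \cite{Nordskova,OY} are built from orthogonal spherical objects in $\Dscr^b(X)$ or in one of its semiorthogonal components. On $\PP^n$ with $n\geq2$ there are no spherical objects and all autoequivalences are standard, so the new components need a different source.

Our $n_0$ is effective but enormous. We prove nothing about small $n$, or about the topology of the principal component.

\subsection{Idea of the proof}
We start with the incidence algebra of a triangulated $3$-manifold. It has spherical modules which are defined over cyclotomic fields and are orthogonal to their Galois conjugates. Twisting by one of them gives a heart which is not Galois-invariant. We map the derived category of this algebra to $\Dscr^b(\PP^n)$ by a functor which is fully faithful only up to a large cohomological degree. This is enough to transport the heart to a subcategory $\Tscr_0\subset\Dscr^b(\PP^n)$.

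The difficulty is to extend a stability condition from $\Tscr_0$ to $\Dscr^b(\PP^n)$ without a semiorthogonal decomposition. In \S\ref{sec:lax} we show that one can always extend from the subcategory of massless objects of a suitable degenerate stability condition (Proposition \ref{prop:extension}). In \S\ref{sec:module} we show that a truncated polynomial ring can be made massless. This rests on a Bogomolov-type inequality for modules over the Beilinson algebra, in which the extremal module is isolated (Proposition \ref{prop:gap}). In \S\ref{sec:main} we use it to climb from $\Tscr_0$ to $\Dscr^b(\PP^n)$ in finitely many steps.

\subsection{Sources of the ideas}
The use of $\Aut(\CC)$ to separate components is due to \cite{Nordskova} and \cite{OY}, building on Sosna \cite{Sosna}. Massless objects, quotient slicings and glued slicings were studied by Broomhead, Pauksztello, Ploog and Woolf \cite{BPPW}. Their deformation theorem allows small changes of the slicing on the massless subcategory, whereas we need arbitrary ones. Lemma \ref{lem:straighten} is a variant of Bridgeland's deformation theorem \cite{Bridgeland}. In \S\ref{sec:module} we imitate the Hermite--Einstein proof of Bogomolov's inequality, using King's metrics \cite{King}, and we use the easy half of L\"uck's approximation argument \cite{Luck}. Local systems as spherical objects are familiar from symplectic topology, see for example \cite{MakWu}.

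\subsection{Conventions and notation}\label{subsec:conv}
We work over $\CC$. Put $N=n+1$, let $V=H^0(\PP^n,\Oscr(1))$ have basis $x_1,\dots,x_N$, and let $S=\bigoplus S^k$ be its symmetric algebra. We write $\Hom^i(E,F)=\Hom(E,F[i])$, and $\langle-\rangle$ for the triangulated subcategory generated by some objects. For $0\leq d\leq n$ put
\[
\Dscr_d=\langle\Oscr,\dots,\Oscr(d)\rangle,\qquad \Lambda_d=\End(\Oscr\oplus\dots\oplus\Oscr(d)).
\]
Then $\Dscr_d\simeq\perf\Lambda_d$, the algebra $\Lambda_d$ has global dimension at most $d$, and $\Dscr_n=\Dscr^b(\PP^n)$ \cite{Beilinson}.

A perfect complex over a finite-dimensional algebra has \emph{width} at most $w$ if its minimal complex of projectives lies in degrees $[-w,w]$. For $E\in\Dscr^b(\PP^n)$ this minimal complex consists of sums of $\Oscr,\dots,\Oscr(n)$, and we write $\|E\|$ for its total rank. The function $\|-\|$ is subadditive on triangles, and $\dim\Hom^*(E,F)\leq C\|E\|\|F\|$ with $C$ depending only on $n$. Objects with bounded $\|E\|$ have finitely many classes in $K_0(\PP^n)$.

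The space of locally finite numerical stability conditions \cite{Bridgeland} is denoted by $\Stab$. For a stability condition $(Z,\Pscr)$ on a triangulated subcategory of $\Dscr^b(\PP^n)$ we always take $Z$ to be defined on $K_0(\PP^n)$. We call it \emph{controlled} if there is a constant $C$ with $\|E\|\leq C|Z(E)|$ for all semistable $E$. This is the mass-Hom bound of \cite{HLR}. It implies the support property, hence local finiteness. We use three standard facts, where $m$ denotes the mass.
\begin{enumerate}
\item[(a)] The mass is subadditive on triangles \cite[Proposition 3.3]{Ikeda}.
\item[(b)] If $E'\subset E$ in the heart and $E$ is semistable, then $\Re Z(E')\geq-|Z(E)|$. Intersecting with the Harder--Narasimhan (HN) filtration, one gets $\Re Z(E')\geq-m(E)$ for arbitrary $E$.
\item[(c)] A stability function on a heart defines a stability condition if, for every $E$, the subobjects $E'$ with $\Re Z(E')\leq|Z(E)|$ have finitely many classes \cite[Proposition 5.3]{Bridgeland}, \cite[\S3]{Bayer}.
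\end{enumerate}
An element $\gamma\in\Aut(\CC)$ acts on complexes through the coefficients of their differentials. It acts trivially on $K_0$, and on stability conditions by $\gamma(Z,\Pscr)=(Z,\gamma\Pscr)$. \emph{Invariant} means fixed by all of $\Aut(\CC)$.

\section{Extending stability conditions from massless subcategories}\label{sec:lax}
Throughout this section $\Tscr\subset\Dscr^b(\PP^n)$ is a full triangulated subcategory.

\subsection{Lax structures}
Let $\Ascr$ be the heart of a bounded t-structure on $\Tscr$. Let $Z\colon K_0(\PP^n)\to\CC$ be a homomorphism such that every $E\in\Ascr$ has $\Im Z(E)>0$ or $Z(E)\in\RR_{\leq0}$. In the second case we assign to $E$ the phase $1$, even if $Z(E)=0$. An object is semistable if no non-zero subobject has larger phase.

\begin{definition}
The pair $(\Ascr,Z)$ is a \emph{lax structure} if the following hold.
\begin{enumerate}
\item[(L1)] HN filtrations exist.
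\item[(L2)] The objects of $\Ascr$ have bounded width.
\item[(L3)] The objects of $\Ascr$ with $Z=0$ are the direct sums of copies of finitely many pairwise non-isomorphic simple objects $U_i$.
\item[(L4)] There is a constant $C$ such that $\|E\|\leq C|Z(E)|$ for every semistable $E\in\Ascr$ with $\Hom(U_i,E)=0$ for all $i$.
\end{enumerate}
Its \emph{massless subcategory} $\Cscr$ is the one generated by the $U_i$.
\end{definition}

By (L3) we have $\Hom^1(U_i,U_j)=0$. The category $\Cscr$ consists of the objects all of whose cohomology objects have $Z=0$, so it is thick in $\Tscr$.

\begin{lemma}\label{lem:add}
Let $(\Ascr,Z)$ be a lax structure on $\Tscr$. Let $U$ be an exceptional object with $\Hom^{\leq1}(U,\Ascr)=\Hom^{\leq1}(\Ascr,U)=0$, whose class is not in the rational span of the classes of $\Tscr$. Then the objects $E\oplus U^{\oplus k}$ with $E\in\Ascr$ form the heart of a lax structure on $\langle\Tscr,U\rangle$ with massless subcategory $\langle\Cscr,U\rangle$.
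\end{lemma}
\begin{proof}
These objects form a category $\Ascr'$ which is closed under extensions and has no negative $\Hom$'s. The cone of any morphism in $\Ascr'$ is an extension of an object of $\Ascr'$ by an object of $\Ascr'[1]$. Hence $\Ascr'$ is a bounded heart in the category it generates \cite[1.3.13--14]{BBD}. Change $Z$ so that $Z(U)=0$, keeping its values on $\Tscr$. Conditions (L1)--(L4) are then inherited.
\end{proof}

\subsection{Straightening a slicing}

\begin{lemma}\label{lem:straighten}
Let $\Rscr$ be a slicing of $\Tscr$, let $Z\colon K_0(\PP^n)\to\CC$ be a homomorphism, and let $0<\eta\leq1/10$. Suppose that there is a constant $C$ such that
\[
\|E\|\leq C|Z(E)|,\qquad |\arg(e^{-i\pi\phi}Z(E))|<\pi\eta
\]
for all $\phi$ and all $0\neq E\in\Rscr(\phi)$. Then $\Tscr$ has a controlled stability condition with central charge $Z$ for which the objects of $\Rscr[\eta,1-\eta]$ have all their phases in $(0,1)$. It is fixed by every $\gamma\in\Aut(\CC)$ which preserves $\Rscr$.
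\end{lemma}
\begin{proof}
Work in the heart $\Bscr=\Rscr(-\frac12,\frac12]$ and put $f=\Im Z$. Let $\Gscr\subset\Bscr$ consist of the objects whose non-zero quotients all have $f>0$. Let $\Fscr$ consist of those whose subobjects all have $f\leq0$. Both classes are closed under extensions, $\Hom(\Gscr,\Fscr)=0$, and
\[
\Rscr[\eta,\tfrac12]\subset\Gscr\subset\Rscr(-\eta,\tfrac12],\qquad
\Rscr(-\tfrac12,-\eta]\subset\Fscr\subset\Rscr(-\tfrac12,\eta).
\]

To see that $(\Gscr,\Fscr)$ is a torsion pair, it suffices to decompose $E\in\Rscr(-\eta,\eta)$. Call $E'\subset E$ strict if $E'$ and $E/E'$ lie in $\Rscr(-\eta,\eta)$. On this category $\Re Z$ is at least a positive multiple of $\|-\|$, so strict subobjects have finitely many classes. Any subobject can be made strict: first discard its part of phases $\leq-\eta$, then adjoin the part of the quotient of phases $\geq\eta$. This increases $f$ unless it changes nothing. Hence $f$ attains a maximum on the subobjects of $E$, and all maximisers are strict. Choose a maximiser $E'$ with $\Re Z(E')$ minimal. Then $E/E'\in\Fscr$. A maximiser $E''\subsetneq E'$ would have $E'/E''\in\Rscr(-\eta,\eta)$ and hence smaller $\Re Z$. So there is none, and $E'\in\Gscr$.

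Let $\Ascr$ be the tilted heart, the extension closure of $\Fscr[1]$ and $\Gscr$. Since $\eta\leq1/10$, there is $C'$ with $\|-\|\leq C'(\Re Z+\Im Z)$ on $\Gscr$ and $\|-\|\leq C'(\Re Z-\Im Z)$ on $\Fscr$. It follows that $Z$ is a stability function on $\Ascr$, and that for $E\in\Ascr$
\begin{equation}\label{eq:size}
\|E\|\leq C'\bigl(\Re Z(E)+\Im Z(E)+2\Re Z(H_\Bscr^{-1}E)\bigr).
\end{equation}
If $E'\subset E$ in $\Ascr$, then $H_\Bscr^{-1}E'$ is a subobject of $H_\Bscr^{-1}E$ with quotient in $\Fscr$. So $\|H_\Bscr^{-1}E'\|$ is bounded in terms of $E$. By \eqref{eq:size}, $\|E'\|$ is bounded as well when $\Re Z(E')\leq|Z(E)|$. Thus (c) gives a stability condition. It is controlled by \eqref{eq:size} and (b), applied to the subobject $(H_\Bscr^{-1}E)[1]$.

We have $\Rscr[\eta,1-\eta]\subset\Ascr$. An object of phase $1$ is $F[1]$ with $F\in\Fscr$ and $f(F)=0$. Such an $F$ has no quotient with $f<0$, so $F[1]\in\Rscr(>1-\eta)$. It therefore has no non-zero morphism to $\Rscr[\eta,1-\eta]$. Finally, $\Ascr$ depends only on $\Rscr$ and $Z$, which gives the last claim.
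\end{proof}

\subsection{The extension}
Fix an invariant lax structure $(\Ascr,Z)$ on $\Tscr$. Fix also a controlled stability condition $\tau=(W,\Qscr)$ on its massless subcategory $\Cscr$, with mass $m$. No compatibility between the two is assumed.

\begin{lemma}\label{lem:approx}
For $a\in\RR$ and $E\in\Tscr$ there are triangles $A\to E\to B$ and $B'\to E\to A'$ with $A,A'\in\Cscr$ and
\[
\Hom(\Qscr(\geq a),B)=0,\qquad\Hom(B',\Qscr(\leq a))=0.
\]
If $a$ is fixed and $E$ has bounded width, then $B,B'$ have bounded width and $m(A)$, $m(A')$, $\|B\|$, $\|B'\|$ are $O(\|E\|)$.
\end{lemma}
\begin{proof}
Choose $k$ with $U_i[-j]\in\Qscr(<a)$ for all $i$ and all $j>k$. An object of $\Qscr(\geq a)$ has no morphisms to these objects, so it is an iterated extension of the $U_i[-j]$ with $j\leq k$. Hence it suffices to achieve $\Hom^{\leq k}(U_i,B)=0$ for all $i$. If $\Hom^{<j}(U_i,E)=0$ for all $i$, then the cone $E_1$ of
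\[
\bigoplus_i\Hom^j(U_i,E)\otimes U_i[-j]\to E
\]
has $\Hom^{\leq j}(U_i,E_1)=0$ for all $i$, and $\|E_1\|=O(\|E\|)$. Iterate this. The number of steps is bounded in terms of $k$ and the width of $E$, and the bound on $m(A)$ follows from (a). The second triangle is dual.
\end{proof}

Take $a=\phi$ and replace $A$ by its truncation in $\Qscr(>\phi)$. This gives a triangle $A\to E\to B$ with $A\in\Qscr(>\phi)$ and $\Hom(\Qscr(>\phi),B)=0$. The same works for $\Qscr(\geq\phi)$, and dually for $\Qscr(<\phi)$.

\begin{proposition}\label{prop:extension}
Given finitely many objects of $\Qscr(0,1)$, there is a controlled stability condition $\sigma$ on $\Tscr$ for which all their phases lie in $(0,1)$, and which is fixed by every $\gamma\in\Aut(\CC)$ fixing $\tau$.
\end{proposition}
\begin{proof}
\emph{Step 1: a slicing of $\Tscr/\Cscr$.} Let $\Pscr$ be the slicing of $\Tscr$ formed by the shifts of the semistable objects of $\Ascr$. In any heart $\Pscr(\phi,\phi+1]$, the objects lying in $\Cscr$ are those with $Z=0$, and they form a Serre subcategory. Let $E\in\Pscr(>\phi)$ and $F\in\Pscr(\leq\phi)$, and let $E\leftarrow E'\to F$ represent a morphism in $\Tscr/\Cscr$. With respect to this heart, the cohomology objects of $E'$ in positive degrees are quotients of cohomology objects of the cone of $E'\to E$. So they lie in $\Cscr$. We may therefore replace $E'$ by its truncation in $\Pscr(>\phi)$, and the morphism is zero. Thus the essential images $\overline\Pscr(\phi)$ form a slicing of $\Tscr/\Cscr$.

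\emph{Step 2: gluing.} Let $\Rscr(\phi)$ consist of the $E\in\Tscr$ whose image lies in $\overline\Pscr(\phi)$ and which satisfy
\[
\Hom(\Qscr(>\phi),E)=0=\Hom(E,\Qscr(<\phi)).
\]
It contains $\Qscr(\phi)$. We claim that $\Rscr$ is a slicing. A morphism which vanishes in $\Tscr/\Cscr$ factors through an object of $\Cscr$. Truncating that object, we get
\begin{equation}\label{eq:vanish}
\left.\begin{gathered}
\Hom_{\Tscr/\Cscr}(E,F)=0\\
\Hom(E,\Qscr(<\phi))=0=\Hom(\Qscr(\geq\phi),F)
\end{gathered}\right\}\ \Longrightarrow\ \Hom(E,F)=0.
\end{equation}
In particular $\Hom(\Rscr(\phi),\Rscr(\phi'))=0$ for $\phi>\phi'$.

We construct the HN filtration of $E$ by induction on the number of HN factors of its image. If there are none, use $\tau$. Otherwise let $\phi$ be their largest phase. After splitting off an object of $\Qscr(>\phi)$ we may assume $\Hom(\Qscr(>\phi),E)=0$. Choose $F\to E$ lifting the first step of the HN filtration in $\Tscr/\Cscr$. By Lemma \ref{lem:approx} we may assume $\Hom(F,\Qscr(<\phi))=0$. Choose a triangle
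\[
A\to\operatorname{Cone}(F\to E)\to E''
\]
with $A\in\Qscr(\geq\phi)$ and $\Hom(\Qscr(\geq\phi),E'')=0$, and let $E'$ be the fibre of $E\to E''$. The triangles $F\to E'\to A$ and $E''[-1]\to E'\to E$ show that $E'\in\Rscr(\phi)$. By induction $E''$ has an HN filtration, and by \eqref{eq:vanish} its phases are less than $\phi$.

\emph{Step 3: an estimate.} Let $\phi\in(0,1]$ and $E\in\Rscr(\phi)$. Write $Z(E)=ze^{i\pi\phi}$ with $z\geq0$, and put $W_\phi=e^{-i\pi\phi}W$. We claim that there is $t\geq0$ with
\begin{equation}\label{eq:estimate}
W_\phi(E)=t+O(z),\qquad\|E\|=O(t+z),
\end{equation}
where the constants do not depend on $E$ or $\phi$.

In $\Tscr/\Cscr$ the object $E$ is isomorphic to some $F_0\in\Pscr(\phi)$. We may assume $\Hom(U_i,F_0)=0$ for all $i$. This is automatic if $\phi<1$, and if $\phi=1$ we divide $F_0$ by $\bigoplus\Hom(U_i,F_0)\otimes U_i$. By (L4), $\|F_0\|=O(z)$. By (L2) and Lemma \ref{lem:approx} we can replace $F_0$ by an object $F$ of bounded width with $\|F\|=O(z)$ and $\Hom(F,\Qscr(\leq2))=0$. The same lemma gives a morphism $A\to F[1]$, with $A\in\Cscr$ and $m(A)=O(z)$, which is an isomorphism on $\Hom(X,-)$ for all $X\in\Qscr(\geq0)$.

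Represent the isomorphism $F\cong E$ in $\Tscr/\Cscr$ by $F\leftarrow F'\to E$, where $F'$ is the fibre of a morphism $F\to J$ with $J\in\Cscr$. This morphism factors through the truncation of $J$ in $\Qscr(>2)$, so we may assume $J\in\Qscr(>2)$. Then $\Hom(J[-1],E)=0$, and $F'\to E$ extends to $F$. We obtain a triangle
\[
F\to E\to K\to F[1],\qquad K\in\Cscr.
\]
Neither $E$ nor $F[1]$ has non-zero morphisms to $\Qscr(<\phi)$, so $K\in\Qscr(\geq\phi)$. Hence $K\to F[1]$ lifts to $K\to A$. For $X\in\Qscr(>\phi)$ we have $\Hom(X,E)=0$, so $K\to A$ is injective on $\Hom(X,-)$ and surjective on $\Hom(X[1],-)$. This means that the fibre of $K\to A$ lies in $\Qscr(\leq\phi)$.

Cut $K$ into pieces $K_2\in\Qscr(>\phi+1)$, $K_1\in\Qscr(\phi,\phi+1]$ and $K_0\in\Qscr(\phi)$. By the last paragraph, $K_2$ is a truncation of $A$, so $m(K_2)\leq m(A)$. Likewise $K_1$ is a subobject of a truncation of $A$ in the heart $\Qscr(\phi,\phi+1]$, so $0\leq\Im W_\phi(K_1)\leq m(A)$. Let $K_1^+\subset K_1$ be the part of phases $>\phi+\frac12$. By (b),
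\begin{align*}
m(K_1)&\leq\Im W_\phi(K_1)+\Re W_\phi(K_1)-2\Re W_\phi(K_1^+)\\
&\leq\Re W_\phi(K_1)+3m(A).
\end{align*}
Finally $W_\phi(K_0)=m(K_0)$. Altogether $W_\phi(K)=m(K)+O(z)$. Since $\tau$ is controlled, $\|K\|=O(m(K))$. So \eqref{eq:estimate} holds with $t=m(K)$.

\emph{Step 4.} Choose $\eta\leq1/10$ such that the given objects lie in $\Qscr[\eta,1-\eta]$. For $E\in\Rscr(\phi)$, \eqref{eq:estimate} gives
\[
e^{-i\pi\phi}(Z+\varepsilon W)(E)=z+\varepsilon t+O(\varepsilon z).
\]
So for small $\varepsilon>0$, Lemma \ref{lem:straighten} applies to $\Rscr$ and $Z+\varepsilon W$. Any $\gamma$ which fixes $\tau$ preserves $\Rscr$.
\end{proof}

\section{A massless module over the Beilinson algebra}\label{sec:module}
Fix $N\geq3$, $k\geq1$ and $\ell\geq2$. In this section a \emph{module} is a finite-dimensional graded $S$-module $Y=Y_0\oplus\dots\oplus Y_\ell$. Let $M$ be the module with $M_i=S^{k+i}$. Put $m_i=\dim M_i$ and
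\[
h_i(Y)=\frac{\dim Y_i}{m_i},\qquad\theta=h_0-h_\ell,\qquad\psi=\sum_{0<i<\ell}(h_i-h_0).
\]
Thus $\theta(M)=\psi(M)=0$. Stability of modules refers to the slope $\mu=\theta/\dim$.

\begin{lemma}\label{lem:M}
The module $M$ is stable, and $\Ext^1(M,M)=0$.
\end{lemma}
\begin{proof}
The ideal $S^{\geq k}$ has a linear free resolution, whose truncation is a projective resolution of $M$. As $\ell\geq2$, for $j=0,1$ this identifies $\Ext^j(M,M)$ with the degree zero part of $\Ext^j_S(S^{\geq k},S)$. The latter equals $\Ext^j_S(S,S)$ because $S$ has depth at least $3$. So $\End M=\CC$ and $\Ext^1(M,M)=0$.

The proper non-zero $\GL(V)$-invariant submodules of $M$ are the $M_{\geq i}$ with $0<i\leq\ell$, and they have negative slope. Hence the first step of the HN filtration is $M$, and so is the sum of the stable submodules of slope zero. So $M$ is polystable, and it is stable since $\End M=\CC$.
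\end{proof}

\subsection{A Bogomolov-type inequality}
We need the inequality for limits of modules, so we state it for operators.

\begin{lemma}\label{lem:bogomolov}
Let $H=H_0\oplus\dots\oplus H_\ell$ be a Hilbert space, with orthogonal projections $e_i$ onto the summands. Let $x_1,\dots,x_N$ be commuting bounded operators of degree one with
\begin{equation}\label{eq:moment}
\sum_\alpha(x_\alpha^*x_\alpha-x_\alpha x_\alpha^*)=\frac{e_0}{m_0}-\frac{e_\ell}{m_\ell}.
\end{equation}
Suppose that the $*$-algebra generated by the $e_i$ and $x_\alpha$ has a faithful positive trace $\tr$ with $\tr e_0=m_0$. Then $\tr e_i\geq m_i$ for all $i$. If equality holds for $0<i<\ell$, then this algebra, with its generators and trace, is isomorphic to $\End_\CC(M)$ with its usual trace, for a suitable Hermitian metric on $M$.
\end{lemma}
\begin{proof}
Put $\rho_i=\sum x_\alpha^*x_\alpha e_i$ for $i<\ell$ and $\rho_i=\sum x_\alpha x_\alpha^*e_i$ for $i>0$. By \eqref{eq:moment} the two definitions agree, $\rho_0=e_0/m_0$ and $\rho_\ell=e_\ell/m_\ell$. By the trace property $\tr\rho_i=1$ for all $i$. Put $T_i=\tr\rho_i^2$ and $u_i=m_iT_i$, so $u_0=u_\ell=1$.

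Fix $0<i<\ell$. Write $a_\alpha=x_\alpha e_{i-1}$, $b_\alpha=x_\alpha e_i$ and
\[
A_{\alpha\beta}=a_\alpha a_\beta^*-\delta_{\alpha\beta}\rho_i/N,\qquad
B_{\alpha\beta}=b_\beta^*b_\alpha-\delta_{\alpha\beta}\rho_i/N.
\]
For the inner product $(A,B)=\sum\tr(A_{\alpha\beta}^*B_{\alpha\beta})$ we find
\[
(A,A)=T_{i-1}-\frac{T_i}N,\quad(B,B)=T_{i+1}-\frac{T_i}N,\quad(A,B)=T_i-\frac{T_i}N.
\]
The last equality uses $b_\alpha a_\beta=b_\beta a_\alpha$. Put $s=k+i$ and $\lambda=s/(N+s)$. Using $sm_i=(N+s-1)m_{i-1}$ and $(s+1)m_{i+1}=(N+s)m_i$, we obtain
\begin{equation}\label{eq:convex}
0\leq(B-\lambda A,B-\lambda A)=\frac{u_{i+1}-u_i}{m_{i+1}}+\lambda^2\,\frac{u_{i-1}-u_i}{m_{i-1}}.
\end{equation}
So the maximum of the $u_i$ is attained at an endpoint, and $u_i\leq1$. By Cauchy--Schwarz, $1\leq T_i\tr e_i$. Hence $\tr e_i\geq m_i$.

Suppose that equality holds. Then $u_i=1$ and $\rho_i=e_i/m_i$ for all $i$, and $B=\lambda A$ by \eqref{eq:convex}. Multiply each $x_\alpha e_i$ by $\sqrt{(N+k+i)m_i}$. The relations become
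\begin{equation}\label{eq:ccr}
x_\beta^*x_\alpha=x_\alpha x_\beta^*+\delta_{\alpha\beta}\quad\text{on }H_i\text{ for }0<i<\ell,
\end{equation}
together with $\sum x_\alpha x_\alpha^*=k+i$ on $H_i$ for $i>0$, and $\sum x_\alpha^*x_\alpha=N+k$ on $H_0$. They also hold on $M$, for the metric in which $x_\alpha^*=\partial/\partial x_\alpha$.

Consider the operators $E_{\alpha\beta}=x_\alpha x_\beta^*$ on $H_1$. By \eqref{eq:ccr}, the product $(E_{\alpha\beta}+\delta_{\alpha\beta})E_{\kappa\nu}$ is symmetric in $\alpha,\kappa$, and $E_{\alpha\beta}(E_{\kappa\nu}+\delta_{\kappa\nu})$ is symmetric in $\beta,\nu$. Applying one symmetry after the other gives
\[
[E_{\alpha\beta},E_{\kappa\nu}]=\delta_{\beta\kappa}E_{\alpha\nu}-\delta_{\alpha\nu}E_{\kappa\beta}.
\]
So $\mathfrak{gl}_N$ acts on $H_1$ by bounded operators, with $E_{\alpha\beta}^*=E_{\beta\alpha}$ and $\sum E_{\alpha\alpha}=k+1$. Integrating to $\mathrm{SU}(N)$, we see that $H_1$ is a Hilbert sum of finite-dimensional irreducible representations. For $\kappa>1$ the first symmetry gives $(E_{11}+1)E_{\kappa\kappa}=E_{\kappa1}E_{1\kappa}$. As $E_{11}\geq0$, the operator $E_{\kappa\kappa}$ kills every highest weight vector. Therefore $H_1\cong S^{k+1}\otimes H'$ for some Hilbert space $H'$.

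The maps $(x_\alpha^*)\colon H_1^N\to H_0$ and $(x_\alpha)\colon H_i^N\to H_{i+1}$ are surjective. So they are determined, up to an isometry of the target, by their Gram matrices. These are $(E_{\alpha\beta})$ for the first map and are given by \eqref{eq:ccr} for $0<i<\ell$. By induction on $i$ we get $H\cong M\otimes H'$, compatibly with all generators. Since $\End M=\CC$, the generated $*$-algebra is $\End_\CC(M)$, whose trace is unique up to a scalar. The rescaling of the $x_\alpha e_i$ is undone by rescaling the metrics on the $M_i$.
\end{proof}

\subsection{The extremal module is isolated}
For modules $Y,Y'$ put
\[
\chi_1(Y,Y')=\dim\Hom(Y,Y')-\dim\Ext^1(Y,Y').
\]
By Lemma \ref{lem:M}, $\chi_1(M,M)=1$.

\begin{proposition}\label{prop:gap}
There is $c>0$ such that $\psi(Y)\geq c\dim Y$ for every stable module $Y\not\cong M$ with $|\mu(Y)|\leq c$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of stable modules $Y\not\cong M$ with $\mu(Y)\to0$ and $\limsup\psi(Y)/\dim Y\leq0$. By King's theorem \cite[Proposition 6.5]{King}, each $Y$ has a Hermitian metric with
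\[
\sum_\alpha(x_\alpha^*x_\alpha-x_\alpha x_\alpha^*)=\frac{e_0}{m_0}-\frac{e_\ell}{m_\ell}-\mu(Y).
\]
By induction on the degree, this equation bounds the operator norms of the $x_\alpha$ uniformly. Pass to a subsequence along which $\Tr_Y(g)/\dim Y$ converges for every word $g$ in the $e_i,x_\alpha,x_\alpha^*$. The GNS construction turns the limit into a faithful trace $\tr$ on an algebra of bounded operators, in which the $x_\alpha$ commute and satisfy \eqref{eq:moment}. We have
\[
\sum_i\tr e_i=1,\qquad\frac{\tr e_\ell}{m_\ell}=\frac{\tr e_0}{m_0},\qquad
\sum_{0<i<\ell}\frac{\tr e_i}{m_i}\leq(\ell-1)\frac{\tr e_0}{m_0}.
\]
So $\tr e_0>0$, and after normalising we are in the equality case of Lemma \ref{lem:bogomolov}. Hence
\begin{equation}\label{eq:moments}
\Tr_Y(g)/h_0(Y)\to\Tr_M(g)\quad\text{for every word }g.
\end{equation}

The groups $\Hom(Y,Y')$ and $\Ext^1(Y,Y')$ are computed by the Koszul complex $K^0\to K^1\xrightarrow{\partial}K^2$, where $K^j=\bigoplus_i\Hom_\CC(\bigwedge^jV\otimes Y_i,Y'_{i+j})$. So
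\[
\chi_1=\dim K^0-\dim K^1+\rk\partial.
\]
For the pair $(M,Y)$, the map $\partial$ is a fixed matrix of polynomials in the $e_i,x_\alpha$, evaluated on $Y$. For the pair $(Y,M)$ the same is true of the transpose of $\partial$. Call this matrix $D$. The eigenvalue counting measures of $D^*D$, divided by $h_0(Y)$, are supported in a fixed interval. By \eqref{eq:moments} they converge weakly to the corresponding measure for $M$. The measure of the open set $(0,\infty)$ is lower semicontinuous under weak limits, so $\liminf\rk D_Y/h_0(Y)\geq\rk D_M$. Therefore
\[
\liminf\frac{\chi_1(M,Y)}{h_0(Y)}\geq1,\qquad\liminf\frac{\chi_1(Y,M)}{h_0(Y)}\geq1.
\]

Thus far along the sequence there are non-zero maps $M\to Y$ and $Y\to M$. The proper non-zero quotients of $M$ have positive slopes, its proper non-zero submodules have negative slopes, and only finitely many slopes occur. So once $|\mu(Y)|$ is small, the first map is injective and the second is surjective. Then $\mu(Y)=0$ and $Y\cong M$, a contradiction.
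\end{proof}

\subsection{The lax structure}
Let $\Ser_d$ be the Serre functor of $\Dscr_d$.

\begin{corollary}\label{cor:block}
Let $0\leq a\leq e$ and $e+3\leq d\leq n$. Put $\Bscr=\langle\Oscr(e+1),\dots,\Oscr(d)\rangle$, and let $U\in\Bscr$ be the component of $\Ser_d\Oscr(a)$ in the semiorthogonal decomposition $\Dscr_d=\langle\Dscr_e,\Bscr\rangle$. Then $\Bscr$ has an invariant lax structure with massless subcategory $\langle U\rangle$, whose heart consists of objects of width at most $d$.
\end{corollary}
\begin{proof}
Take $\ell=d-e-1$ and $k=e+1-a$. The functor $\bigoplus_{i=0}^\ell\RHom(\Oscr(d-i),-)$ identifies $\Bscr$ with the bounded derived category of modules. By Serre duality it sends $U$ to $M^\vee$, where $(Y^\vee)_i=Y_{\ell-i}^*$. Replace $\theta(Y)$ by $-\theta(Y^\vee)$ and $\psi(Y)$ by $\psi(Y^\vee)$. Then Lemma \ref{lem:M} and Proposition \ref{prop:gap} hold for $U$. After multiplying first $\psi$ and then $\theta$ by suitable large integers, both are integral and
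\begin{equation}\label{eq:linear}
\dim Y\leq\psi(Y)+|\theta(Y)|\quad\text{for all stable }Y\not\cong U.
\end{equation}

Let $\Gscr$ and $\Fscr$ consist of the modules whose stable factors have slopes $>0$ and $\leq0$, respectively. Let $\Ascr$ be the extension closure of $\Fscr[1]$ and $\Gscr$, and put $Z=\psi+i\theta$. The heart $\Ascr$ is invariant, and its objects have width at most $\ell+1\leq d$. By \eqref{eq:linear},
\begin{equation}\label{eq:G}
\dim G\leq\psi(G)+\theta(G)\quad\text{for }G\in\Gscr.
\end{equation}
An object of $\Ascr$ with $\Im Z=0$ is $F[1]$ with $F$ semistable of slope zero. By \eqref{eq:linear} it has $Z\leq0$, with equality exactly when $F$ is a sum of copies of $U$. This gives (L3), with the single simple object $U[1]$.

The heart $\Ascr$ is noetherian. Indeed, along a chain $E_1\subset E_2\subset\dots\subset E$ we may assume that $\Im Z$ is constant, and then the $(E_j/E_1)[-1]$ are submodules of $H^{-1}(E/E_1)$. For $E'\subset E$ we have $H^{-1}E'\subset H^{-1}E$ and, by \eqref{eq:G},
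\[
-\Re Z(E')\leq\psi(H^{-1}E')+\Im Z(E).
\]
So $-\Re Z(E')$ is bounded above. Since $Z$ is integral, the phases of the subobjects of $E$ attain a maximum. A maximal subobject of that phase is semistable, and all non-zero subobjects of the quotient have smaller phase. Repeating this gives (L1).

Let $F\in\Fscr$ satisfy $\Hom(U,F)=0$. By the long exact sequence, $\chi_1(U,-)$ is superadditive on extensions. Since $\chi_1(U,F)\leq0$, the number of stable factors of $F$ isomorphic to $U$ is at most $\sum\dim\Ext^1(U,Y)$, summed over the other stable factors $Y$. With \eqref{eq:linear} this gives
\begin{equation}\label{eq:F}
\dim F\leq C(\psi(F)-\theta(F))
\end{equation}
for a constant $C$. Now let $E\in\Ascr$ be semistable with $\Hom(U[1],E)=0$, and put $F=H^{-1}E$ and $G=H^0E$. As in (b), the subobject $F[1]$ gives $\psi(F)\leq|Z(E)|$. Hence $\psi(G)\leq2|Z(E)|$. Also $\theta(G)$ and $-\theta(F)$ are at most $|Z(E)|$. So \eqref{eq:G} and \eqref{eq:F} prove (L4).
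\end{proof}

\section{Disconnectedness of Stab for projective spaces}\label{sec:main}

\subsection{Strategy}
We distinguish components by the following invariant.

\begin{lemma}\label{lem:strategy}
The stabiliser in $\Aut(\CC)$ of a point of $\Stab(\PP^n)$ is constant on connected components and on orbits of $\Aut\Dscr^b(\PP^n)$.
\end{lemma}
\begin{proof}
The first claim is the argument of \cite[Lemma 2.1]{Nordskova}. Each $\gamma$ acts by a homeomorphism which preserves central charges. The central charge map is locally injective, so the fixed locus of $\gamma$ is open as well as closed.

By \cite[Theorem 3.1]{BO}, $\Aut\Dscr^b(\PP^n)$ is generated by the shift, by $-\otimes\Oscr(1)$ and by $\PGL_N(\CC)$. The first two commute with $\Aut(\CC)$. The last acts trivially on $\Stab(\PP^n)$, because a connected algebraic group acting on a smooth projective variety fixes every locally finite numerical stability condition \cite[Corollary 3.5.2]{Polishchuk}.
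\end{proof}

So it suffices to realise infinitely many stabilisers on one projective space.

\subsection{Construction}
\subsubsection{The spherical objects}
For a finite poset $\Pi$ let $\CC\Pi$ be its incidence algebra.

\begin{lemma}\label{lem:spherical}
There is a finite poset $\Pi$, with $\CC\Pi$ of global dimension at most $3$, which has the following property. For every odd prime $p$ there are $3$-spherical $\CC\Pi$-modules $\Lscr_\zeta$, indexed by the primitive $p$-th roots of unity, such that $\gamma\Lscr_\zeta\cong\Lscr_{\gamma\zeta}$ for $\gamma\in\Aut(\CC)$ and $\Hom^*(\Lscr_\zeta,\Lscr_{\zeta'})=0$ for $\zeta\neq\zeta'$.
\end{lemma}
\begin{proof}
Give $\RR^2\times\RR$ the Heisenberg group law
\[
(u,s)(u',s')=(u+u',s+s'+\det(u,u')).
\]
Its left quotient $\Xi'$ by the lattice $\ZZ^2\times\ZZ$ is a circle bundle over a torus, with non-zero Euler class. The map $t(u,s)=(-u,s+\frac12)$ induces a free orientation-preserving involution of $\Xi'$. Let $\Xi$ be the quotient, a closed oriented $3$-manifold. Its fundamental group is generated by $t$ and the two standard translations $x,y$, with relations
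\[
xy=t^4yx,\qquad txt^{-1}=x^{-1},\qquad tyt^{-1}=y^{-1}.
\]
Let $\Lscr_\zeta$ be the local system with basis $v_j$, $j\in\ZZ/p$, and monodromy
\[
xv_j=\zeta^{4j}v_j,\qquad yv_j=v_{j+1},\qquad tv_j=\zeta v_{-j}.
\]

The circle fibre $t^2$ acts by $\zeta^2$. So $\Lscr_\zeta^*\otimes\Lscr_{\zeta'}$ has no cohomology for $\zeta\neq\zeta'$. On $\Xi'$, the local system $\Lscr_\zeta^*\otimes\Lscr_\zeta$ is the sum of the lines spanned by the operators $x^ay^b$ with $a,b\in\ZZ/p$. These are pulled back from the torus. They are non-trivial, hence acyclic, unless $a=b=0$. Moreover $t$ acts by $-1$ on $H^1(\Xi',\CC)=\CC^2$. So on $\Xi$ this local system has $H^0=\CC$ and $H^1=0$. By Poincar\'e duality $H^2=0$ and $H^3=\CC$.

Triangulate $\Xi$ and let $\Pi$ be the poset of simplices, ordered so that $\CC\Pi$-modules are the sheaves constructible for the triangulation. Its chains have length at most $3$, which bounds the global dimension. The category $\perf\CC\Pi$ is a full subcategory of the derived category of sheaves on $\Xi$ \cite[\S8.1]{KS}. Poincar\'e--Verdier duality gives $\Hom(\Lscr_\zeta,E)^*\cong\Hom(E,\Lscr_\zeta[3])$, naturally in $E$. Hence $\Lscr_\zeta$ is $3$-spherical.
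\end{proof}

\subsubsection{Approximate embeddings}
Let $L\geq0$. Call a perfect complex $G$ over a finite-dimensional algebra \emph{$L$-rigid} if $\Hom^i(G,G)=0$ for all $i\leq L$ with $i\neq0$.

\begin{lemma}\label{lem:functor}
Let $G$ be $L$-rigid and defined over $\QQ$, and put $\Gamma=\End G$. There is an exact functor $\Psi$ on $\perf\Gamma$ with $\Psi(\Gamma)=G$, which commutes with $\Aut(\CC)$. For $E,F$ of width at most $w$, it is bijective on $\Hom^i(E,F)$ for all $i\leq L-2w$.
\end{lemma}
\begin{proof}
Over $\QQ$ we have morphisms of dg algebras
\[
\Gamma\xleftarrow{\ \sim\ }\tau_{\leq0}\RHom(G,G)\to\RHom(G,G),
\]
and $\Psi$ is extension of scalars. The cone of the second morphism has cohomology in degrees $>L$. So the cone of $\RHom(E,F)\to\RHom(\Psi E,\Psi F)$ has cohomology in degrees $>L-2w$.
\end{proof}

We obtain $L$-rigid objects from the Serre functors $\Ser_d$. They are defined over $\QQ$, and $\Ser_d^{\pm1}$ raises widths by at most $d$.

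\begin{lemma}\label{lem:serre}
Let $e\leq d\leq n$, and let $E,F\in\Dscr_e$ have width at most $w$.
\begin{enumerate}
\item There are natural morphisms $\Ser_eE\to\Ser_dE$, transitive in $e\leq d$, which induce isomorphisms $\Hom^*(F,\Ser_eE)\cong\Hom^*(F,\Ser_dE)$.
\item $\Hom^i(\Ser_dE,F)=0$ for $i<d-e-2w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On $\Dscr_e$, both $\Hom(-,\Ser_eE)$ and $\Hom(-,\Ser_dE)$ are identified with $\Hom(E,-)^*$. Apply Yoneda's lemma.

(2) It suffices to treat $E=\Oscr(a)$, $F=\Oscr(b)$ and $w=0$. The $\Lambda_d$-module $\Ser_d\Oscr(a)$ is the graded $S$-module $I$ with $I_{-c}=(S^{c-a})^*$ for $a\leq c\leq d$. The multiplicity of $\Oscr(c)$ in the $j$-th term of its minimal resolution is the dimension of the Koszul homology of $I$ at $\bigwedge^jV\otimes I_{-c-j}$. This vanishes if $c+j>d$. If $c+j<d$, it agrees with the Koszul homology of the whole graded dual of $S$, which vanishes for $j\neq N$. So $\Oscr(c)$ occurs only in the term $j=d-c$. Only the terms with $c\leq b\leq e$ map to $\Oscr(b)$, and the claim follows.
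\end{proof}

\subsubsection{Posets}
Let $\Gamma_{m,\nu}$ be the tensor product of $\Lambda_m$ with the path algebra of the linearly oriented quiver $A_\nu$. The category $\perf\Gamma_{m,\nu}$ is generated by $\nu$ copies of $\Dscr_m$. Writing $E^{(q)}$ for the object $E$ in the $q$-th copy, we have $\Hom^*(E^{(q)},F^{(q')})=\Hom^*(E,F)$ if $q\leq q'$, and zero otherwise.

\begin{lemma}\label{lem:poset}
Let $\Pi$ be a poset with $\nu$ elements and let $L\geq0$. There are $m$ and $v$, depending only on $\nu$ and $L$, such that for all $n\geq m$ the following holds. The category $\perf\Gamma_{m,\nu}$ has a full exceptional collection, defined over $\QQ$ and of width at most $v$, whose last $\nu$ terms add up to an $L$-rigid object with endomorphism algebra $\CC\Pi$.
\end{lemma}
\begin{proof}
For integers $0=c_0<c_1<\dots<c_\nu=m$ consider the fully faithful functors
\[
\Phi_i=\Ser_{c_i}\Ser_{c_{i-1}}^{-1}\colon\Dscr_{c_{i-1}}\to\Dscr_{c_i}.
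\]
Define objects $X_I$ for $I\subset\{1,\dots,\nu\}$ by $X_\varnothing=\Oscr$ and $X_{I\cup\{i\}}=\Phi_iX_I$ for $I\subset\{1,\dots,i-1\}$. Lemma \ref{lem:serre}(1) gives natural morphisms $E\to\Phi_iE$, which make the $X_I$ into a commutative cube. For $I,J\subset\{1,\dots,i-1\}$ we get
\[
\Hom^*(X_I,X_J)\cong\Hom^*(X_I,\Phi_iX_J)\cong\Hom^*(\Phi_iX_I,\Phi_iX_J).
\]
By Lemma \ref{lem:serre}(2), $\Hom^{\leq L}(\Phi_iX_I,X_J)=0$ once $c_i$ is large in terms of $L$ and $c_0,\dots,c_{i-1}$. Choose the $c_i$ in this way. By induction, $\Hom^{\leq L}(X_I,X_J)$ is one-dimensional and spanned by the morphism of the cube if $I\subset J$, and is zero otherwise.

Each $X_I$ belongs to a full exceptional collection of $\Dscr_m$. Indeed, Serre functors preserve full exceptional collections, and a collection in $\Dscr_{c_{i-1}}$ is completed in $\Dscr_{c_i}$ by line bundles.

Number the elements of $\Pi$ as $1,\dots,\nu$, compatibly with its order $\preceq$. Put $I(q)=\{q':q'\preceq q\}$ and $G_q=X_{I(q)}^{(q)}$. Then $\bigoplus G_q$ is $L$-rigid with endomorphism algebra $\CC\Pi$. Concatenate full collections of the $\nu$ copies of $\Dscr_m$ containing the $G_q$, and mutate the other terms to the left past the $G_q$. The number of mutations is bounded in terms of $m$ and $\nu$. A mutation of objects of width at most $w$ has width at most $3w+1$, so the widths are bounded independently of $n$.
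\end{proof}

\subsubsection{A tower of massless subcategories}

\begin{lemma}\label{lem:tower}
Given $m\geq0$, $\nu\geq2$ and $L\geq0$, there is $n_0\geq m$ such that for every $n\geq n_0$ there are subcategories
\[
\Tscr_0\subset\Tscr_1\subset\dots\subset\Tscr_r=\Dscr^b(\PP^n)
\]
with the following properties.
\begin{enumerate}
\item $\Tscr_0$ is generated by objects defined over $\QQ$, with linearly independent classes in $K_0(\PP^n)$, whose sum is $L$-rigid with endomorphism algebra $\Gamma_{m,\nu}$.
\item Each $\Tscr_{j-1}$ is the massless subcategory of an invariant lax structure on $\Tscr_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $r=(\nu-1)(m+1)$. Let $a_{-m},\dots,a_r$ be the sequence $0,\dots,m$ repeated $\nu$ times. Put $d_j=m$ for $j\leq0$. We will choose $d_1,\dots,d_r$ with $d_j\geq d_{j-1}+3$. Each $d_j$ will only have to exceed a bound which depends on $L,d_0,\dots,d_{j-1}$ and not on $n$. So we can take $d_r=n$ for all large $n$. Define
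\[
Y_j=\Ser_{d_j}\Oscr(a_j)\quad(-m\leq j\leq r),\qquad
\Tscr_j=\langle\Dscr_{d_j},Y_{j+1},\dots,Y_r\rangle\quad(0\leq j\leq r).
\]

(1) The objects $Y_{-m},\dots,Y_0$ form a full exceptional collection of $\Dscr_m$, so the $Y_j$ generate $\Tscr_0$. For $j\geq1$, the functional $\chi(\Oscr(d_j),-)$ vanishes on $\Dscr_{d_{j-1}}$ but not on $Y_j$. So the classes are independent. For $i\leq j$, Lemma \ref{lem:serre}(1) gives $\Hom^*(Y_i,Y_j)=\Hom(\Oscr(a_i),\Oscr(a_j))$, compatibly with composition. For $i<j$ and $j\geq1$, Lemma \ref{lem:serre}(2) gives $\Hom^{\leq L}(Y_j,Y_i)=0$ if $d_j>3d_{j-1}+L$. This proves (1).

(2) Fix $j\geq1$. Start with the lax structure of Corollary \ref{cor:block} for $(a,e,d)=(a_j,d_{j-1},d_j)$, with massless subcategory $\langle U\rangle$. We enlarge it repeatedly by Lemma \ref{lem:add}. At each stage let $w$ be the current bound on the widths in the heart; initially $w=d_j$.

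First add $\Oscr(b)[w+2]$ for $b=d_{j-1},\dots,0$ in turn. There are no morphisms of any degree from the current heart to $\Oscr(b)$, and the shift gives the vanishing in the other direction.

Then add $Y_i[-w-2]$ for $i=j+1,\dots,r$ in turn. At that stage the current heart $\Ascr$ lies in $\Dscr_{d_{i-1}}$, and $w$ depends only on $d_0,\dots,d_{i-1}$. By Serre duality, $\Hom^*(\Ascr,Y_i)$ lies in degrees $[-w,w]$. Hence $\Hom^{\leq1}(\Ascr,Y_i[-w-2])=0$. By Lemma \ref{lem:serre}(2), $\Hom^{\leq1}(Y_i[-w-2],\Ascr)=0$ provided that $d_i>d_{i-1}+3w+3$. This is one lower bound on $d_i$ for each $j<i$, of the promised form.

The result is an invariant lax structure on $\Tscr_j$. Its massless subcategory is $\langle U,\Dscr_{d_{j-1}},Y_{j+1},\dots,Y_r\rangle$. This equals $\Tscr_{j-1}$, because the cone of $U\to Y_j$ lies in $\Dscr_{d_{j-1}}$.
\end{proof}

\subsection{Infinitely many connected components}

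\begin{theorem}\label{thm:main}
There is an integer $n_0$ with the following property. For every $n\geq n_0$ and every odd prime $p$ there is a stability condition $\sigma_p\in\Stab(\PP^n)$, satisfying the support property and the mass-Hom bound, whose stabiliser in $\Aut(\CC)$ is
\[
\Aut\bigl(\CC/\QQ(e^{2\pi i/p})\bigr).
\]
The $\sigma_p$ lie in pairwise distinct connected components, and no two of these components are related by an autoequivalence. In particular, $\Stab(\PP^n)$ and $\Stab(\PP^n)/\Aut\Dscr^b(\PP^n)$ have infinitely many connected components.
\end{theorem}
\begin{proof}
Call a finite set of objects \emph{simple-minded} if the only morphisms of degree $\leq0$ between its members are multiples of the identities. Its extension closure is then a bounded heart of finite length in the category it generates, with the given objects as simples. Indeed, in an iterated extension of their shifts, two adjacent factors in the wrong order are glued by zero or by an isomorphism, so they can be swapped or cancelled.

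Take $\Pi$ from Lemma \ref{lem:spherical}, put $\nu=|\Pi|$, and let $\zeta=e^{2\pi i/p}$. The spherical twist
\[
T_\zeta(E)=\operatorname{Cone}(\RHom(\Lscr_\zeta,E)\otimes\Lscr_\zeta\to E)
\]
is an autoequivalence of $\perf\CC\Pi$ \cite{ST}. Applying it to the simple modules gives a generating simple-minded set $\mathbb E_\zeta$, whose members have width at most $4$. Its heart contains
\begin{equation}\label{eq:objects}
T_\zeta(\Lscr_\zeta)=\Lscr_\zeta[-2]\quad\text{and}\quad T_\zeta(\Lscr_{\zeta'})=\Lscr_{\zeta'}
\end{equation}
for all primitive $p$-th roots of unity $\zeta'\neq\zeta$.

Lemmas \ref{lem:poset} and \ref{lem:functor}, with $L=8$, give $m$, $v$ and a functor
\[
\Psi_1\colon\perf\CC\Pi\to\perf\Gamma_{m,\nu}.
\]
The set $\Psi_1(\mathbb E_\zeta)$ is simple-minded, has width at most $v+4$, and generates the same category as the last $\nu$ terms of the exceptional collection. Adjoin the remaining terms from right to left, each shifted far enough to have no morphisms of degree $\leq0$ to the objects already chosen. We obtain a simple-minded set $\mathbb F_\zeta$ which generates $\perf\Gamma_{m,\nu}$. Its members have width at most some $w$ which depends only on $m$, $\nu$ and $v$. In particular $w$ depends neither on $n$ nor on $p$.

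Now apply Lemma \ref{lem:tower} with $L=2w$. This fixes $n_0$. For $n\geq n_0$, Lemma \ref{lem:functor} gives $\Psi_2\colon\perf\Gamma_{m,\nu}\to\Tscr_0$. The set $\Psi_2(\mathbb F_\zeta)$ is simple-minded, generates $\Tscr_0$, and has linearly independent classes in $K_0(\PP^n)$. Assign the central charge $i$ to each of its members. This defines a controlled stability condition $\tau_0$ on $\Tscr_0$, fixed by every $\gamma$ with $\gamma\zeta=\zeta$. Put $\Psi=\Psi_2\Psi_1$. The images under $\Psi$ of the objects \eqref{eq:objects} are non-zero and $\tau_0$-semistable of phase $\frac12$.

Apply Proposition \ref{prop:extension} to these objects $r$ times, along the tower. We obtain a controlled stability condition $\sigma_p$ on $\Dscr^b(\PP^n)$ which is fixed by every $\gamma$ with $\gamma\zeta=\zeta$. Its heart contains $\Psi(\Lscr_\zeta)[-2]$, as well as $\Psi(\Lscr_{\zeta'})$ for all $\zeta'\neq\zeta$.

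Suppose that $\gamma$ fixes $\sigma_p$ and $\gamma\zeta=\zeta'\neq\zeta$. Then the heart also contains
\[
\gamma\Psi(\Lscr_\zeta)[-2]\cong\Psi(\Lscr_{\zeta'})[-2].
\]
This is impossible, as a heart cannot contain two different shifts of a non-zero object. So the stabiliser of $\sigma_p$ is $\Aut(\CC/\QQ(\zeta))$. These groups are different for different $p$, and Lemma \ref{lem:strategy} gives the remaining claims.
\end{proof}

\begin{corollary}
If $N\geq2n_0$ and $0<k<N$, then $\Stab(\Gr(k,N))$ has infinitely many connected components.
\end{corollary}
\begin{proof}
By duality we may assume that $d=N-k\geq n_0$. Taking $d_r=d$ in Lemma \ref{lem:tower}, the proof above gives controlled stability conditions with the same stabilisers on $\Dscr_d\subset\Dscr^b(\PP^{N-1})$. The symmetric powers $S^a\mathcal U^*$, $0\leq a\leq d$, of the dual tautological bundle have endomorphism algebra $\Lambda_d$, and they belong to Kapranov's full strong exceptional collection \cite{Kapranov}. So $\Dscr_d$ embeds in $\Dscr^b(\Gr(k,N))$, with an orthogonal complement generated by an exceptional collection defined over $\QQ$.

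Adjoin far shifts of these exceptional objects to the heart as in Lemma \ref{lem:add}, now with central charge $i$. This is possible because, by Serre duality, a fixed object has morphisms to and from a bounded heart in only finitely many degrees. It preserves the support property and the stabiliser. The first part of the proof of Lemma \ref{lem:strategy} applies unchanged.
\end{proof}

\end{document}
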